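\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[bookmarks,bookmarksnumbered]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\LL}{\mathrm{L}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cA}{\mathcal{A}}
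\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ot}{\mathbin{\overline{\otimes}}}

\title[Rigidity for Higman--Thompson group factors]{Rigidity for von Neumann algebras of Higman--Thompson groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the von Neumann algebras of the Higman--Thompson groups $V_{n,r}$: the II$_1$ factor $\LL(V_{n,r})$ is isomorphic to an amplification $\LL(V_{m,s})^t$ if and only if $t=1$ and the two groups are isomorphic. In particular, these factors have trivial fundamental group. We also prove that none of them is stably isomorphic to the factor of a Higman--Thompson group $T_{m,s}$ of the circle, or of a higher-dimensional Brin--Thompson group. It follows that Thompson's groups $F$, $T$ and $V$ give three non-isomorphic II$_1$ factors.

The classification comes from an analogue of Rubin's reconstruction theorem: up to unitary conjugacy, every isomorphism respects the subalgebras attached to clopen partitions of the Cantor set. Our proof adapts the method of hulls that Horbez and Ioana developed for graph products.
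\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}
A countable group $G$ with infinite conjugacy classes (ICC) generates a II$_1$ factor $\LL(G)$, and much of $G$ can be lost in the process. All amenable ICC groups give the same factor \cite{Co76}. According to the recent preprints \cite{OAI26,Sh26}, all nonabelian free groups and all fundamental groups of closed orientable hyperbolic surfaces also give a single factor. In the other direction, Popa's deformation/rigidity theory has produced groups that are completely determined by their factors, see for instance \cite{IPV13,CIOS23}.

This paper is about the isomorphism problem for the factors of Thompson's groups and their relatives. Thompson's groups $F\subset T\subset V$ act on the interval, the circle and the Cantor set, respectively, and $T$ and $V$ were the first known infinite finitely presented simple groups, see \cite{CFP96}. Higman \cite{Hi74} placed $V=V_{2,1}$ in a family $V_{n,r}$, where $n\geq 2$ and $r\geq1$, and Brown \cite{Br87} studied the corresponding groups $T_{n,r}\subset V_{n,r}$. Brin \cite{Br04} introduced higher-dimensional versions, which lead to groups $kV_{n,r}$ with $1V_{n,r}=V_{n,r}$. At the level of groups the isomorphism problem for $V_{n,r}$ is solved: by work of Higman and Pardo \cite{Hi74,Pa11}, see also \cite{DMP14},
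\begin{equation}\label{pardo}
V_{n,r}\cong V_{m,s}\quad\Longleftrightarrow\quad n=m\ \text{ and }\ \gcd(n-1,r)=\gcd(m-1,s).
\end{equation}
Moreover, Rubin's theorem \cite{Ru89} shows that every such isomorphism is induced by a homeomorphism of the underlying Cantor sets.

Less is known about the associated factors. Jolissaint \cite{Jo98} proved that $\LL(F)$ is McDuff. Haagerup and Olesen \cite{HO17} proved that $T$ and $V$ are not inner amenable, which separates $\LL(F)$ from $\LL(T)$ and $\LL(V)$. Their theorem was extended to $T_{n,1}$ and $V_{n,1}$ by Bashwinger and Zaremsky \cite{BZ22}. These groups have the Haagerup property \cite{Fa03,Hu09}, and de Santiago, DeBonis and Khan \cite{dSDK23} showed that their factors are prime. The last three properties are shared by all of the groups $T_{n,1}$ and $V_{n,1}$. To our knowledge, it was open whether $\LL(T)\cong \LL(V)$, whether any two of the factors $\LL(V_{n,r})$ are non-isomorphic, and what the fundamental group of $\LL(V)$ is.

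We answer these three questions. The model for our proof is the work of Horbez and Ioana \cite{HI25}, who recover a graph from the pattern of commuting subalgebras in a graph product von Neumann algebra. We show that the clopen subsets of the Cantor set can take the place of the subgraphs.

\subsection{Rigidity results}
Let $G=kV_{n,r}$ and let $X$ be the Cantor set on which it acts (see Section~\ref{groups} for the definitions). For a clopen set $U\subset X$, the \emph{rigid stabilizer} $G_U$ consists of the elements of $G$ that are the identity outside $U$. The \emph{class} $[U]\in\Z/(n-1)\Z$ is the number of pieces in a decomposition of $U$ into standard boxes; thus $[X]=r$. As usual, $N^t$ denotes the amplification of a II$_1$ factor $N$ by $t>0$, and two II$_1$ factors are \emph{stably isomorphic} if one is isomorphic to an amplification of the other.

\begin{main}\label{cantor}
Let $G=kV_{n,r}$ and $H=V_{m,s}$, acting on their Cantor sets $X$ and $Y$. Let $t>0$ and let $\theta:\LL(G)\to\LL(H)^t$ be a $*$-isomorphism.

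Then $t=1$, and there is a group isomorphism $\kappa:\Z/(n-1)\Z\to\Z/(m-1)\Z$ with $\kappa(r)=s$ and the following property. For every partition $(U_1,\dots,U_\ell)$ of $X$ into nonempty clopen sets, there are a partition $(W_1,\dots,W_\ell)$ of $Y$ into nonempty clopen sets and a unitary $u\in\LL(H)$ such that
\[
\theta(\LL(G_{U_i}))=u\LL(H_{W_i})u^*\quad\text{and}\quad [W_i]=\kappa([U_i]),\qquad 1\leq i\leq\ell.
\]
Moreover, every partition of $Y$ into nonempty clopen sets arises in this way.
\end{main}

If the second group acts on the circle, the same analysis ends in a contradiction with connectedness.

\begin{main}\label{circle}
Let $n,m\geq2$ and $k,r,s\geq1$. Then $\LL(kV_{n,r})$ and $\LL(T_{m,s})$ are not stably isomorphic.
\end{main}

\subsection{Applications}

\subsubsection*{Classification results}
Theorem~\ref{cantor} gives the complete classification of the factors $\LL(V_{n,r})$.

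\begin{mcor}\label{classification}
Let $n,m\geq2$ and $r,s\geq1$. The following are equivalent:
\begin{enumerate}
\item $\LL(V_{n,r})$ and $\LL(V_{m,s})$ are isomorphic.
\item $\LL(V_{n,r})$ and $\LL(V_{m,s})$ are stably isomorphic.
\item $n=m$ and $\gcd(n-1,r)=\gcd(m-1,s)$.
\item The groups $V_{n,r}$ and $V_{m,s}$ are isomorphic.
\end{enumerate}
\end{mcor}

Theorem~\ref{circle} completes the classification of the factors of Thompson's three original groups.

\begin{mcor}\label{FTV}
No two of $\LL(F)$, $\LL(T)$ and $\LL(V)$ are stably isomorphic.
\end{mcor}

The invariant $(\Z/(n-1)\Z,r)$ does not see the dimension $k$. Nevertheless, the unitary conjugacy in Theorem~\ref{cantor} allows us to single out dimension one.

\begin{mcor}\label{brin}
If $k\geq2$, then $\LL(kV_{n,r})$ is not stably isomorphic to any $\LL(V_{m,s})$.
\end{mcor}

\subsubsection*{Fundamental groups}
The fundamental group of a II$_1$ factor $N$ is $\mathcal F(N)=\{t>0\mid N^t\cong N\}$. The first factors for which it is trivial were found by Popa \cite{Po06a}. Since $\LL(F)$ is McDuff, $\mathcal F(\LL(F))=\mathbb R_+^*$. The opposite holds for $V$.

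\begin{mcor}\label{fundamental}
We have $\mathcal F(\LL(V_{n,r}))=\{1\}$ for all $n\geq2$ and $r\geq1$.
\end{mcor}

\begin{remark}
We do not compare the factors $\LL(T_{m,s})$ with each other, nor the factors $\LL(kV_{n,r})$ with each other when $k\geq2$. Our argument needs a spectral gap for a rigid stabilizer in one group and a proper cocycle on the other. We have the former for $kV_{n,r}$, and the latter for subgroups of $V_{m,s}$.
\end{remark}

\subsection{Comments on the proofs}
The strategy of \cite{HI25} has three steps. Commuting subalgebras are located inside parabolic subalgebras. Since the possible locations are closed under intersection, each subalgebra has a hull, and the hulls recover the graph. Finally, tensor product decompositions attach an amplification constant to every vertex, and the relations among these constants force all of them to be $1$. We follow the same three steps, with $\LL(G_U)$ and its relative commutant $\LL(G_{X\setminus U})$ in place of a vertex algebra and the algebra of its link.

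\subsubsection*{Locating a commuting pair}
In \cite{HI25} this step rests on amalgamated free product decompositions. We use instead Farley's proper cocycle \cite{Fa03}, whose associated deformation already appears in \cite{dSDK23}. It only gives \emph{almost} central vectors for $\LL(G_U)$, in the basic constructions of the subalgebras $\LL(H_W)$. These bimodules are weakly contained in the trivial bimodule, because each $\LL(H_W)$ is a relative commutant. A spectral gap computed inside the group $G$ therefore applies to them, and yields central vectors. The idea of passing from weak containment to containment by a spectral gap is taken from \cite{IM22,BMO20}.

\subsubsection*{Hulls}
Clopen sets satisfy no descending chain condition, so we cannot choose a smallest $W$ such that $\LL(G_U)$ embeds into $\LL(H_W)$. Moreover, the mere existence of such an embedding says nothing about $W$, since every proper rigid stabilizer is conjugate into every nontrivial one. We therefore keep track of the projection $e(U,W)$ onto the space of all intertwiners. These projections obey the same rules as the statements ``$f(U)\subset W$'' about a surjective map $f:X\to Y$. We prove that they all commute and that disjoint sets have disjoint hulls. This gives Theorem~\ref{circle}, and a matching of clopen partitions in the setting of Theorem~\ref{cantor}.

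\subsubsection*{Amplification constants}
Matched partitions give matched tensor product decompositions, and hence a positive constant for each clopen set. The role of the cycles in \cite[Section~11]{HI25} is played by partitions into three pieces. They show that the constants form a homomorphism from the finite group $\Z/(n-1)\Z$ to $\mathbb R_+^*$.

\section{Preliminaries}

\subsection{Rigid stabilizers}
Let $G$ be a countable group of homeomorphisms of a Cantor set $X$. For a clopen set $U$ we write $U^c=X\setminus U$, and let $G_U$ be the pointwise stabilizer of $U^c$. Then $G_U\cap G_{U'}=G_{U\cap U'}$, and $G_U$ commutes with $G_{U^c}$. From now on, a \emph{partition} of $X$ is an ordered partition $\cU=(U_1,\dots,U_\ell)$ into $\ell\geq2$ nonempty clopen sets. We put $G_\cU=G_{U_1}\times\dots\times G_{U_\ell}\subset G$.

The group $G$ is \emph{micro-supported} if $G_U\neq\{1\}$ for every nonempty clopen set $U$. In that case each such $G_U$ is infinite.

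\begin{lemma}\label{commutants}
Assume that $G$ is micro-supported and let $U\subset X$ be clopen.
\begin{enumerate}
\item $\LL(G_U)'\cap\LL(G)=\LL(G_{U^c})$. In particular, $\LL(G_U)$ is a II$_1$ factor if $U\neq\emptyset$, and $\LL(G_\cU)'\cap\LL(G)=\C1$ for every partition $\cU$.
\item There are unitaries $w_j\in\LL(G_U)$ such that $w_j^*xw_j\to\E_{\LL(G_{U^c})}(x)$ weakly, for every $x\in\LL(G)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $g\notin G_{U^c}$, there is a nonempty clopen set $U'\subset U$ with $gU'\cap U'=\emptyset$. For $b\in G_{U'}$, the element $b^{-1}gb$ agrees with $gb$ on $U'$. These conjugates are therefore distinct, so $G_U$ acts by conjugation on $G\setminus G_{U^c}$ with infinite orbits. This gives (1). By Neumann's lemma there are $b_j\in G_U$ such that $b_j^{-1}gb_j\to\infty$ for all $g\notin G_{U^c}$. The corresponding canonical unitaries satisfy (2).
\end{proof}

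\subsection{Thompson's groups and their generalizations}\label{groups}
Let $C_n=\{0,\dots,n-1\}^{\mathbb N}$ and $X=\{1,\dots,r\}\times C_n^k$. An index $i$ and finite words $w_1,\dots,w_k$ determine a \emph{box} $B=\{i\}\times w_1C_n\times\dots\times w_kC_n$, of \emph{depth} $|w_1|+\dots+|w_k|$, together with the chart
\[
\iota_B:C_n^k\to B,\qquad \iota_B(x_1,\dots,x_k)=(i,w_1x_1,\dots,w_kx_k).
\]
The group $kV_{n,r}$ consists of the homeomorphisms of $X$ that are locally of the form $\iota_{B'}\circ\iota_B^{-1}$. We write $V_{n,r}=1V_{n,r}$.

Give a box of depth $j$ the measure $n^{-j}$. The measure of a clopen set $U$ lies in $\Z[1/n]$, and its image $[U]$ in $\Z[1/n]/(n-1)\Z[1/n]=\Z/(n-1)\Z$ counts the boxes in any decomposition of $U$. Subdividing one box adds $n-1$ boxes, so two nonempty clopen sets of the same class can be cut into the same number of boxes. This gives the following properties of $G=kV_{n,r}$.
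\begin{enumerate}
\item[(V1)] $G$ is micro-supported, and the stabilizer of a partition $\cU$ is $G_\cU$. Two partitions $(U_i)$ and $(U_i')$ of the same length are in the same orbit if and only if $[U_i]=[U_i']$ for all $i$.
\item[(V2)] Every nonempty clopen set has nonempty proper clopen subsets of every class. Hence, if $(U_1,U_2,U_3)$ is a partition and $U_1',U_2'$ are disjoint nonempty clopen sets, then some $g\in G$ satisfies $gU_1\subset U_1'$ and $gU_2\subset U_2'$.
\end{enumerate}

The lexicographic order induces a cyclic order on $Y=\{1,\dots,s\}\times C_m$, and $T_{m,s}$ is the subgroup of $V_{m,s}$ that preserves it. This group is micro-supported. Its action descends to the circle along the continuous surjection
\[
\pi:Y\to\mathbb R/s\Z,\qquad \pi(i,y)=i+\sum_{j\geq1}y_jm^{-j}.
\]
The subdivision argument shows that $T_{m,s}$ is transitive on the nonempty proper clopen intervals of a given class. Consequently, when $H$ is any of the groups $kV_{m,s}$ or $T_{m,s}$, acting on its Cantor set $Y$, we have:
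\begin{enumerate}
\item[(P)] If $W\neq Y$ and $W'\neq\emptyset$ are clopen, then $hW\subset W'$ for some $h\in H$.
\end{enumerate}

We call two clopen sets $W,W'\subset Y$ \emph{separated} if they are disjoint, in the case $H=kV_{m,s}$, and if $\pi(W)\cap\pi(W')=\emptyset$, in the case $H=T_{m,s}$. In both cases this relation is $H$-invariant, and every clopen set $W\neq Y$ is separated from some nonempty clopen set.

\subsection{Bimodules and tensor products}
For von Neumann subalgebras $A,B$ of a II$_1$ factor $P$, Popa's notation $A\prec_PB$ means that $\LL^2(P)$ contains a nonzero $A$-$B$-subbimodule of finite right dimension \cite[Theorem~2.1]{Po06b}.

A bimodule between II$_1$ factors is \emph{invertible} if the two factors are each other's commutants. Equivalently, its left and right dimensions are finite and have product $1$. An invertible bimodule is irreducible. We need the following form of a result of Ozawa and Popa.

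\begin{lemma}\label{splitting}
Let $A_i,B_i$ be II$_1$ factors, $1\leq i\leq\ell$, and let $\cK$ be an invertible $(A_1\ot\cdots\ot A_\ell)$-$(B_1\ot\cdots\ot B_\ell)$-bimodule. Assume that, for every $i$, it contains a nonzero $A_i$-$B_i$-subbimodule of finite right dimension, and one of finite left dimension.

Then $\cK\cong\cK_1\otimes\dots\otimes\cK_\ell$ for some invertible $A_i$-$B_i$-bimodules $\cK_i$.
\end{lemma}

\begin{proof}
Assume that $\ell\geq2$ and write the two tensor products as $A_1\ot A$ and $B_1\ot B$. After amplifying $B_1$, we may assume that both are equal to one factor $P$ and that $\cK=\LL^2(P)$. Then $A_1\prec_PB_1$ and $B_1\prec_PA_1$. By \cite[Proposition~12]{OP04}, see also \cite[Lemma~2.8]{HI25}, these two conditions give a decomposition $P=A_1^c\ot A^{1/c}$ and a unitary of $P$ that conjugates $A_1^c$ onto $B_1$ and $A^{1/c}$ onto $B$. Thus $\cK\cong\cK_1\otimes\cK'$ with $\cK_1$ and $\cK'$ invertible. As an $A$-$B$-bimodule, $\cK$ is a multiple of $\cK'$. Hence $\cK'$ inherits the hypothesis for $i\geq2$, and we conclude by induction.
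\end{proof}

\section{Intertwining projections and hulls}\label{hulls}

In this section we refine the relation $\prec$ to a projection and establish the rules that these projections obey. As in the work of Ishan, Peterson and Ruth \cite{IPR24}, we encode an isomorphism by two commuting group actions on $\mathbb B(\cH)$.

\begin{notation}\label{setup}
Let $G,H$ be countable ICC groups and $\theta:\LL(G)\to\LL(H)^t$ a $*$-isomorphism.
\begin{enumerate}
\item Put $M=\LL(G)$ and $N=\LL(H)$, with canonical unitaries $(u_g)$ and $(v_h)$. Using $\theta$, identify $M=p(\mathbb M_d(\C)\otimes N)p$, where $(\Tr\otimes\tau)(p)=t$.
\item Let $\cH=p(\C^d\otimes\LL^2(N))$, whose elements we view as columns. This is an invertible $M$-$N$-bimodule of right dimension $t$ and left dimension $1/t$.
\item Let $(g,h)\in G\times H$ act on $\cM=\mathbb B(\cH)$ by conjugation with the unitary $\xi\mapsto u_g\xi v_h^*$. We denote this action by a dot and fixed point algebras by superscripts. Thus $\cM^H=M$.
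\end{enumerate}
\end{notation}

For a subgroup $\Delta\subset H$, the algebra $\cM^\Delta=p(\mathbb M_d(\C)\otimes\langle N,e_{\LL(\Delta)}\rangle)p$ is an amplified basic construction. Its canonical trace $\Tr_\Delta$ measures the dimension of right $\LL(\Delta)$-submodules of $\cH$. If $\zeta_1,\dots,\zeta_d$ are the columns of $p$ and $\varphi(x)=\sum_i\langle x\zeta_i,\zeta_i\rangle$, then
\begin{equation}\label{trace}
\Tr_\Delta(x)=\sum_{h\in H/\Delta}\varphi(h\cdot x),\qquad x\in\cM^\Delta_+.
\end{equation}
Passing to the conjugate bimodule exchanges $G$ and $H$. So we also have a trace $\Tr_\Sigma$ on $\cM^\Sigma$ for every subgroup $\Sigma\subset G$, and every statement in this section has a mirror version.

\subsection{Intertwining projections}

\begin{definition}
For subgroups $\Sigma\subset G$ and $\Delta\subset H$, let $[\Sigma\prec\Delta]$ be the supremum of all projections $q\in\cM^{\Sigma\times\Delta}$ with $\Tr_\Delta(q)<\infty$. Define $[\Delta\prec\Sigma]$ in the same way, using $\Tr_\Sigma$.
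\end{definition}

\begin{remark}\label{basic}
The following facts are immediate from the definition.
\begin{enumerate}
\item The projection $[\Sigma\prec\Delta]$ is central in $\cM^{\Sigma\times\Delta}$. It dominates the left and right supports of every $\Sigma$-invariant element of $\LL^2(\cM^\Delta,\Tr_\Delta)$, as one sees by taking spectral projections.
\item We have $(g,h)\cdot[\Sigma\prec\Delta]=[g\Sigma g^{-1}\prec h\Delta h^{-1}]$.
\item If $\Sigma$ is infinite, then $[\Sigma\prec\{1\}]=0$, because $\LL(\Sigma)$ is diffuse.
\end{enumerate}
\end{remark}

The hulls of \cite{HI25} are based on an intersection property for parabolic subalgebras \cite[Corollary~3.5]{HI25}. At the level of intertwining projections, this property holds for arbitrary subgroups.

\begin{proposition}\label{intersection}
For all subgroups $\Sigma\subset G$ and $\Delta_1,\Delta_2\subset H$, we have
\[
[\Sigma\prec\Delta_1]\,[\Sigma\prec\Delta_2]=[\Sigma\prec\Delta_1\cap\Delta_2].
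\]
\end{proposition}

\begin{proof}
For $x\in\cM^\Delta_+$, the sum $T_\Delta(x)=\sum_{h\in H/\Delta}h\cdot x$ belongs to the extended positive part of $\cM^H=M$. Let $\mathcal J(\Delta)$ be the set of $x\in\cM^{\Sigma\times\Delta}_+$ for which $T_\Delta(x)$ is bounded.

We first check that the supports of the elements of $\mathcal J(\Delta)$ have supremum $[\Sigma\prec\Delta]$. These elements have finite trace by \eqref{trace}, which gives one inequality. Conversely, let $q\in\cM^{\Sigma\times\Delta}$ be a projection of finite trace. Since $\varphi$ restricts to a faithful trace on $M$, we have $T_\Delta(q)\in\LL^1(M)$. The spectral projections $z_j=\mathbf 1_{[0,j]}(T_\Delta(q))$ lie in $\cM^{\Sigma\times H}$ and increase to $1$. So $z_jqz_j\in\mathcal J(\Delta)$ and $z_jqz_j\to q$ strongly.

Put $\Delta_0=\Delta_1\cap\Delta_2$ and $e_i=[\Sigma\prec\Delta_i]$. If $x\in\mathcal J(\Delta_0)$ and $i\in\{1,2\}$, then $x\leq\sum_{h\in\Delta_i/\Delta_0}h\cdot x$, and this sum belongs to $\mathcal J(\Delta_i)$. Hence $e_0\leq e_i$.

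Now let $x\in\mathcal J(\Delta_2)$ and let $q\in\cM^{\Sigma\times\Delta_1}$ be a projection with $\Tr_{\Delta_1}(q)<\infty$. Since $\Delta_1/\Delta_0$ injects into $H/\Delta_2$, we have
\[
\sum_{h\in\Delta_1/\Delta_0}h\cdot(qxq)\leq\|T_{\Delta_2}(x)\|\,q.
\]
By \eqref{trace}, $\Tr_{\Delta_0}(qxq)<\infty$, and so $(1-e_0)qx^{1/2}=0$. Varying $x$ gives $(1-e_0)qe_2=0$. The projections $q$ form an increasing net with limit $e_1$. Therefore $e_1e_2=e_0e_1e_2=e_0$.
\end{proof}

\subsection{Passing to relative commutants}
The next result is a localized version of \cite[Lemma~3.5]{Va08}.

\begin{proposition}\label{duality}
Let $\Sigma,\Sigma'\subset G$ be subgroups with $\LL(\Sigma)'\cap M=\LL(\Sigma')$, and let $\Delta,\Delta'\subset H$ be commuting subgroups. Then $[\Sigma\prec\Delta]\leq[\Delta'\prec\Sigma']$.
\end{proposition}

\begin{proof}
The projection $z=1-[\Delta'\prec\Sigma']$ is fixed by $\Sigma'\times\Delta'$, and also by $\Sigma\times\Delta$ in view of Remark~\ref{basic}(2). If the conclusion fails, then $z\cH$ contains a nonzero $\LL(\Sigma)$-$\LL(\Delta)$-bimodule of finite right dimension. After cutting by a central projection of $\LL(\Delta)$, this bimodule is finitely generated on the right \cite[Lemma~A.1]{Va07}. We obtain a nonzero row $\xi=(\xi_1,\dots,\xi_l)$ with entries in $z\cH$ and a possibly non-unital $*$-homomorphism $\psi:\LL(\Sigma)\to\mathbb M_l(\C)\otimes\LL(\Delta)$ such that $x\xi=\xi\psi(x)$ for all $x\in\LL(\Sigma)$.

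The element $\xi\xi^*\in\LL^1(M)$ commutes with $\LL(\Sigma)$, so its spectral projections lie in $\LL(\Sigma')$ and commute with $z$. Multiplying $\xi$ by one of them gives a nonzero bounded row $a=(a_1,\dots,a_l)$, with entries in $z\cH$, such that $xa=a\psi(x)$. For $h\in\Delta'$, the unitary $v_h=1\otimes v_h$ commutes with the range of $\psi$. Hence
\begin{equation}\label{incommutant}
av_ha^*\in\LL(\Sigma)'\cap M=\LL(\Sigma'),\qquad h\in\Delta'.
\end{equation}

Define $R_i:\LL^2(\LL(\Sigma'))\to\cH$ by $R_i(b)=ba_i$, and put $S=\sum_iR_iR_i^*$. Then $S\in\cM^{\Sigma'}_+$ has finite trace and $S=zSz$. The operator $R_i^*R_j$ is right multiplication by $t\,\E_{\LL(\Sigma')}(a_ja_i^*)$, and replacing each $a_i$ by $a_iv_h^*$ replaces $S$ by $h\cdot S$. Put $y=a^*a\in\mathbb M_l(\C)\otimes N$, and compute $2$-norms of matrices over $N$ with $\Tr\otimes\tau$. For $h,h'\in\Delta'$, the Cauchy--Schwarz inequality and \eqref{incommutant} give
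\begin{align*}
\Tr_{\Sigma'}\big((h\cdot S)(h'\cdot S)\big)
&=t\sum_{i,j}\|\E_{\LL(\Sigma')}(a_iv_h^*v_{h'}a_j^*)\|_2^2\\
&\geq\frac tl\,\|av_h^*v_{h'}a^*\|_2^2
=\frac tl\,(\Tr\otimes\tau)\big(v_hyv_h^*\,v_{h'}yv_{h'}^*\big).
\end{align*}
So, for every finitely supported probability measure $\mu$ on $\Delta'$,
\[
\Big\|\sum_h\mu(h)\,h\cdot S\Big\|_{2,\Tr_{\Sigma'}}^2\geq\frac tl\Big\|\sum_h\mu(h)v_hyv_h^*\Big\|_2^2\geq\frac t{l^2}(\Tr\otimes\tau)(y)^2>0.
\]
The element of minimal norm in the closed convex hull of $\Delta'\cdot S$ is therefore a nonzero $\Delta'$-invariant element of $\LL^2(\cM^{\Sigma'},\Tr_{\Sigma'})$. It is supported under $z$, which contradicts Remark~\ref{basic}(1).
\end{proof}

\subsection{The hull of a rigid stabilizer}
Assume now that $G$ and $H$ are micro-supported groups of homeomorphisms of Cantor sets $X$ and $Y$. For clopen sets $U\subset X$ and $W\subset Y$, put
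\[
e(U,W)=[G_U\prec H_W].
\]
We think of $e(U,W)$ as the part of $\cH$ on which the hull of $\LL(G_U)$ is contained in $\LL(H_W)$.

\begin{corollary}\label{rules}
For all clopen sets $U,U'\subset X$ and $W,W'\subset Y$, the following hold:
\begin{enumerate}
\item $e(U,W)=[H_{W^c}\prec G_{U^c}]$ and $(g,h)\cdot e(U,W)=e(gU,hW)$.
\item $e(U,W)e(U,W')=e(U,W\cap W')$ and $e(U,W)e(U',W)=e(U\cup U',W)$. In particular, $e(U,W)$ is decreasing in $U$ and increasing in $W$.
\item $e(U,\emptyset)=0$ if $U\neq\emptyset$, and $e(X,W)=0$ if $W\neq Y$.
\item If $U\cap U'=\emptyset$ and $W\cap W'=\emptyset$, then $e(U,W)$ and $e(U',W')$ commute.
\item $\cM^{G_\cU\times H}=\cM^{G\times H_\cW}=\C1$ for all partitions $\cU$ of $X$ and $\cW$ of $Y$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Lemma~\ref{commutants}(1), Proposition~\ref{duality} and its mirror version give
\[
[G_U\prec H_W]\leq[H_{W^c}\prec G_{U^c}]\leq[G_U\prec H_W].
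\]
Together with Remark~\ref{basic}(2), this proves (1). Applying Proposition~\ref{intersection} and Remark~\ref{basic}(3) to both descriptions of $e(U,W)$ gives (2) and (3). In (4), the projection $e(U',W')$ belongs to $\cM^{G_U\times H_W}$, in which $e(U,W)$ is central. Finally, (5) restates the last assertion of Lemma~\ref{commutants}(1).
\end{proof}

\section{Commuting subalgebras of Higman--Thompson group factors}\label{commuting}

So far, $e(U,W)$ could vanish whenever $U\neq\emptyset$ and $W\neq Y$. The aim of this section is to exclude this.

\begin{theorem}\label{location}
In the setting of Notation~\ref{setup}, assume that $G=kV_{n,r}$ and that $H$ is $V_{m,s}$ or $T_{m,s}$.

Then $e(U_0,W_0)\neq0$ for some clopen sets $U_0\neq\emptyset$ and $W_0\neq Y$.
\end{theorem}

We keep these assumptions throughout the section. For a clopen set $W\subset Y$, let $\rho_W$ be the representation of $G$ by conjugation on the $M$-bimodule
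\[
\LL^2(\cM^{H_W},\Tr_{H_W})=p\big(\mathbb M_d(\C)\otimes\LL^2(\langle N,e_{\LL(H_W)}\rangle)\big)p.
\]
Let $\rho$ be the direct sum of countably many copies of each $\rho_W$ with $W\neq Y$. By Remark~\ref{basic}(1), we have to find a nonzero $\rho(G_{U_0})$-invariant vector.

\subsection{Almost invariant vectors}
The next lemma uses the cocycle of Farley \cite{Fa03} (see also \cite{Hu09}), the Gaussian deformation of \cite{PS12,Si11}, and Popa's commutation argument \cite{Po08}. Compare \cite{dSDK23}.

\begin{lemma}\label{almost}
If a subgroup $\Sigma\subset G$ has infinite centralizer, then $\rho|_\Sigma$ has almost invariant vectors.
\end{lemma}

\begin{proof}
Let $\cA$ be the set of charts $\iota_B:C_m\to Y$, where $B$ runs over the boxes of $Y$, and let $\cX=\{h\circ\iota_B\mid h\in H,\ \iota_B\in\cA\}$. The group $H$ acts on $\cX$ by composition. The stabilizer of a point of $\cX^j$, for $j\geq1$, is the pointwise stabilizer of a nonempty clopen set. So it has the form $H_W$ with $W\neq Y$.

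For $h\in H$, the set $\mathcal T_h$ of boxes $B$ with $h\circ\iota_B\notin\cA$ is finite, and it is closed under passing to larger boxes. We have $|h\cA\,\triangle\,\cA|=|\mathcal T_h|+|\mathcal T_{h^{-1}}|$. If this number is at most $R$, then the maximal boxes outside $\mathcal T_h$, and those outside $\mathcal T_{h^{-1}}$, have depth at most $R$. The element $h$ is determined by a bijection between these two families, so there are only finitely many such $h$. Thus $b(h)=\mathbf 1_{h\cA}-\mathbf 1_\cA$ is a proper $1$-cocycle of $H$ in $\ell^2_{\mathbb R}(\cX)$.

Let $Q$ be the abelian tracial von Neumann algebra generated by unitaries $\omega(\xi)$, $\xi\in\ell^2_{\mathbb R}(\cX)$, with $\omega(\xi+\eta)=\omega(\xi)\omega(\eta)$ and $\tau(\omega(\xi))=\exp(-\|\xi\|^2)$. Let $\widetilde N=Q\rtimes H$ be the crossed product by the Gaussian action. The representation of $H$ on $\LL^2(Q)\ominus\C1$ is the sum of the symmetric powers of $\ell^2(\cX)$, so it embeds into $\bigoplus_{j\geq1}\ell^2(\cX^j)$. Therefore the $N$-bimodule $\LL^2(\widetilde N)\ominus\LL^2(N)$ embeds into a direct sum of bimodules
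\begin{equation}\label{quasiregular}
\ell^2(H/H_W)\otimes\ell^2(H)\cong\LL^2(\langle N,e_{\LL(H_W)}\rangle),\qquad W\neq Y,
\end{equation}
where $H$ acts diagonally on the left, and on the second factor on the right.

For $\varepsilon>0$, the formula $\alpha_\varepsilon(v_h)=\omega(\varepsilon b(h))v_h$ defines a trace-preserving embedding $\alpha_\varepsilon:N\to\widetilde N$, and $\|\alpha_\varepsilon(x)-x\|_2\to0$ as $\varepsilon\to0$, for all $x\in N$. Since $\E_N(\alpha_\varepsilon(v_h))=\exp(-\varepsilon^2\|b(h)\|^2)v_h$, the operator $\E_N\circ\alpha_\varepsilon$ is compact on $\LL^2(N)$. We apply $\alpha_\varepsilon$ and $\E_N$ to matrices entrywise.

Let $g_1,g_2,\dots$ be distinct elements of the centralizer of $\Sigma$, and put
\[
\eta_{\varepsilon,j}=p\big(\alpha_\varepsilon(u_{g_j})-\E_N(\alpha_\varepsilon(u_{g_j}))\big)p.
\]
By \eqref{quasiregular}, these vectors lie in a subrepresentation of $\rho$. As $u_{g_j}\to0$ weakly, compactness gives
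\[
\liminf_j\|\eta_{\varepsilon,j}\|_2\geq\|p\|_2-2\|\alpha_\varepsilon(p)-p\|_2.
\]
For $g\in\Sigma$, the elements $\alpha_\varepsilon(u_g)$ and $\alpha_\varepsilon(u_{g_j})$ commute. Since $x\mapsto p(x-\E_N(x))p$ is an $M$-bimodular contraction, we get
\[
\|u_g\eta_{\varepsilon,j}-\eta_{\varepsilon,j}u_g\|_2\leq2\|\alpha_\varepsilon(u_g)-u_g\|_2\quad\text{for all }j.
\]
It remains to take $\varepsilon$ small and then $j$ large.
\end{proof}

\subsection{Spectral gap}

\begin{lemma}\label{weak}
The representation $\rho$ is weakly contained in the conjugation representation of $G$ on $\ell^2(G)$.
\end{lemma}

\begin{proof}
Fix $W$, and write $e_W=e_{\LL(H_W)}$ and $\E=\E_{\LL(H_W)}$. By Lemma~\ref{commutants}(2) there are unitaries $w_j\in\LL(H_{W^c})$ with $w_j^*xw_j\to\E(x)$ weakly for all $x\in N$. For $x,y,x',y'\in N$ we obtain
\[
\langle xw_jy,x'w_jy'\rangle\longrightarrow\tau\big(\E(x'^*x)\,yy'^*\big)=\langle xe_Wy,x'e_Wy'\rangle.
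\]
Hence $xe_Wy\mapsto(xw_jy)_j$ is an $N$-bimodular isometry from $\LL^2(\langle N,e_W\rangle)$ into a Hilbert space ultrapower of $\LL^2(N)$. After tensoring with $\mathbb M_d(\C)$ and cutting by $p$, it embeds $\rho_W$ into an ultrapower of the conjugation representation on $\LL^2(M)=\ell^2(G)$.
\end{proof}

The following lemma is a relative version of non-inner amenability. We use the method of Haagerup and Olesen \cite{HO17}, see also \cite{BZ22}, which is to find a nonamenable subgroup in which centralizers are amenable.

\begin{lemma}\label{gap}
There is a nonempty clopen set $U_0\neq X$ such that the conjugation representation of $G_{U_0}$ on $\ell^2(G\setminus G_{U_0^c})$ has no almost invariant vectors.
\end{lemma}

\begin{proof}
Consider the $(n+1)$-regular tree, with a cyclic order on the edges at each vertex. The group $\Lambda\cong\Z/2\Z*\Z/(n+1)\Z$ of automorphisms preserving these orders is nonamenable and acts properly. The half-tree cut off by an oriented edge is canonically an ordered rooted $n$-ary tree, and $\Lambda$ respects this structure. Using the two sides of one edge, identify the boundary of the tree with $D=00C_n\cup01C_n\subset C_n$. Then every element of $\Lambda$ acts on $D$ locally by maps of the form $wx\mapsto w'x$.

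Put $U_0=\{1\}\times D^k$, and let $\Lambda_i\subset G_{U_0}$ be the copy of $\Lambda$ that acts on the $i$-th coordinate of $U_0$. Let $S_i$ be the set of $g\in G$ whose centralizer in $\Lambda_i$ is amenable.

\begin{claim}
$G\setminus G_{U_0^c}\subset S_1\cup\dots\cup S_k$.
\end{claim}

Let $g\notin S_1\cup\dots\cup S_k$. Let $Z_i\subset D$ be the set of attracting fixed points of the hyperbolic elements of $\Lambda_i$ that commute with $g$. The centralizer of $g$ in $\Lambda_i$ is a non-elementary group of tree automorphisms, so $Z_i$ is nonempty and has no isolated points.

Choose hyperbolic elements $c_i\in\Lambda_i$ that commute with $g$, with attracting points $c_i^+$, and put $c=c_1\cdots c_k$. The set of points moved by $c$ has closure $U_0$, so $gU_0=U_0$. Under iteration of $c$, all points of a dense open subset of $U_0$ converge to $c^+=(1,c_1^+,\dots,c_k^+)$. Hence $gc^+=c^+$. Varying the $c_i$, we see that $g$ fixes $\{1\}\times Z_1\times\dots\times Z_k$ pointwise.

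On a box containing $c^+$, the map $g$ has the form $w_ix\mapsto w_i'x$ in the $i$-th coordinate. Such a map has at most one fixed point unless $w_i=w_i'$. As $c_i^+$ is not isolated in $Z_i$, it follows that $g$ is the identity on a neighborhood $O$ of $c^+$. It is then the identity on $\bigcup_jc^{-j}O$, whose closure contains $U_0$. So $g\in G_{U_0^c}$, which proves the claim.

If there were almost invariant vectors, there would be a $G_{U_0}$-invariant mean on $G\setminus G_{U_0^c}$. It would give measure zero to each $S_i$, because the nonamenable group $\Lambda_i$ acts on $S_i$ with amenable stabilizers. This contradicts the claim.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{location}]
Let $U_0$ be given by Lemma~\ref{gap} and put $\Sigma=G_{U_0}$. This group acts trivially on $\ell^2(G_{U_0^c})$. So there are a finite set $S\subset\Sigma$ and $\delta>0$ such that $a=\sum_{g\in S}(1-g)^*(1-g)\in\C[\Sigma]$ acts as $0$ on $\ell^2(G_{U_0^c})$ and is at least $\delta$ on its orthogonal complement. Therefore the inequalities
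\[
a^2\geq\delta a\qquad\text{and}\qquad\delta(1-g)^*(1-g)\leq4a\quad(g\in\Sigma)
\]
hold in the conjugation representation on $\ell^2(G)$. By Lemma~\ref{weak}, they hold in $\rho$.

The centralizer of $\Sigma$ contains the infinite group $G_{U_0^c}$. By Lemma~\ref{almost}, $0$ belongs to the spectrum of $\rho(a)$. By the first inequality it is an isolated point, hence an eigenvalue. By the second inequality, the corresponding eigenvectors are $\Sigma$-invariant. Thus some $\rho_{W_0}$ with $W_0\neq Y$ has a nonzero $\Sigma$-invariant vector, and $e(U_0,W_0)\neq0$.
\end{proof}

\section{Separating the hulls: Proof of Theorem \ref{circle}}\label{separating}

We now pass from one nonzero intertwining projection to a statement about all partitions. For partitions $\cU=(U_1,\dots,U_\ell)$ of $X$ and $\cW=(W_1,\dots,W_\ell)$ of $Y$, put
\[
e(\cU,\cW)=e(U_1,W_1)\cdots e(U_\ell,W_\ell).
\]
This is a projection by Corollary~\ref{rules}(4).

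\begin{proposition}\label{partitions}
In the setting of Notation~\ref{setup}, let $G=kV_{n,r}$ and let $H$ be $k'V_{m,s}$ or $T_{m,s}$. Assume that $e(U_0,W_0)\neq0$ for some clopen sets $U_0\neq\emptyset$ and $W_0\neq Y$.

Then for every partition $\cU$ of $X$ we have $\bigvee_\cW e(\cU,\cW)=1$, where $\cW$ runs over the partitions of $Y$ of the same length whose pieces are pairwise separated.
\end{proposition}

\begin{proof}
For disjoint clopen sets $U,U'\subset X$, define
\[
\sigma(U,U')=\bigvee\{e(U,W)e(U',W')\mid W\text{ and }W'\text{ are separated}\}.
\]
This projection is fixed by $H$ and by $G_U\times G_{U'}\times G_{(U\cup U')^c}$. By Corollary~\ref{rules}(5), it is $0$ or $1$.

\begin{claim}\label{sigma}
If $(U_1,U_2,U_3)$ is a partition of $X$, then $\sigma(U_1,U_2)=1$.
\end{claim}

\begin{proof}[Proof of Claim \ref{sigma}]
By Corollary~\ref{rules}(3), $W_0\neq\emptyset$. Choose a nonempty clopen set $W'$ separated from $W_0$. The projection $\bigvee_{U\neq\emptyset}e(U,W')$ is fixed by $G$ and by $H_{W'}\times H_{Y\setminus W'}$. By (P) there is $h\in H$ with $hW_0\subset W'$, so this projection dominates $h\cdot e(U_0,W_0)\neq0$. It is therefore equal to $1$, and we can choose $U'\neq\emptyset$ with
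\[
e(U_0,W_0)\,e(U',W')\neq0.
\]
The two factors are dominated by $e(U_0\cap U',W_0)$ and $e(U_0\cap U',W')$, whose product is $e(U_0\cap U',\emptyset)$. So $U_0\cap U'=\emptyset$ by Corollary~\ref{rules}(3), and $\sigma(U_0,U')=1$.

By (V2) there is $g\in G$ with $gU_1\subset U_0$ and $gU_2\subset U'$. Then $g\cdot\sigma(U_1,U_2)=\sigma(gU_1,gU_2)\geq\sigma(U_0,U')=1$.
\end{proof}

\begin{claim}\label{abelian}
The projections $e(U,W)$ all commute.
\end{claim}

\begin{proof}[Proof of Claim \ref{abelian}]
Any two clopen subsets of $X$ are unions of pieces of one partition with at least three pieces. By Corollary~\ref{rules}(2), it is thus enough to show that $e(U_1,W_1')$ and $e(U_2,W_2')$ commute when $(U_1,U_2,U_3)$ is a partition and $W_1',W_2'$ are arbitrary.

Let $W_1,W_2$ be separated and put $q=e(U_1,W_1)e(U_2,W_2)$. By parts (2) and (4) of Corollary~\ref{rules},
\begin{align*}
e(U_1,W_1')e(U_2,W_2')\,q&=e(U_1,W_1')\,e(U_2,W_2\cap W_2')\,e(U_1,W_1)\\
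&=e(U_1,W_1\cap W_1')\,e(U_2,W_2\cap W_2').
\end{align*}
The last expression is unchanged when the indices $1$ and $2$ are exchanged. So the commutator of $e(U_1,W_1')$ and $e(U_2,W_2')$ vanishes on the range of $q$. By Claim~\ref{sigma}, these ranges span a dense subspace of $\cH$.
\end{proof}

Let $\cU=(U_1,\dots,U_\ell)$ with $\ell\geq3$. We have $\sigma(U_i,U_j)=1$ for all $i<j$. Multiply these equalities in the abelian von Neumann algebra provided by Claim~\ref{abelian}, and for each $i$ intersect the sets that are paired with $U_i$. By Corollary~\ref{rules}(2), we get that the products $e(U_1,W_1)\cdots e(U_\ell,W_\ell)$, with $W_1,\dots,W_\ell$ pairwise separated, have supremum $1$. Such a product is dominated by $e(X,W_1\cup\dots\cup W_\ell)$. If it is nonzero, Corollary~\ref{rules}(3) shows that the $W_i$ are nonempty and cover $Y$. This proves the proposition for $\ell\geq3$.

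Finally, Corollary~\ref{rules}(2) gives
\begin{equation}\label{merge}
e(U,W)\,e(U',W')\leq e(U\cup U',W\cup W').
\end{equation}
So the case $\ell=2$ follows from the case $\ell=3$ by cutting $U_1$ in two.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{circle}]
Suppose that $\LL(kV_{n,r})\cong\LL(T_{m,s})^t$. By Theorem~\ref{location} and Proposition~\ref{partitions}, there is a partition $(W_1,W_2)$ of $Y$ with separated pieces. Then $\pi(W_1)$ and $\pi(W_2)$ are disjoint nonempty closed sets that cover the circle, which is impossible.
\end{proof}

\section{Eliminating the amplification: Proof of Theorem \ref{cantor}}\label{amplification}

In this section $G=kV_{n,r}$ and $H=V_{m,s}$, and we keep Notation~\ref{setup}. We say that partitions $\cU$ of $X$ and $\cW$ of $Y$ of the same length are \emph{matched} if $e(\cU,\cW)\neq0$. By Theorem~\ref{location}, the results of Section~\ref{separating} apply. In particular, by \eqref{merge}, merging corresponding pieces of $\cU$ and $\cW$ can only increase $e(\cU,\cW)$.

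\begin{lemma}\label{matching}
The partitions matched with a given partition of $X$ form one $H$-orbit, and those matched with a given partition of $Y$ form one $G$-orbit. If $\cU$ and $\cW$ are matched and $q=e(\cU,\cW)$, then the following hold:
\begin{enumerate}
\item $\sum_{h\in H/H_\cW}h\cdot q=\sum_{g\in G/G_\cU}g\cdot q=1$.
\item As an $\LL(G_\cU)$-$\LL(H_\cW)$-bimodule, $q\cH\cong\cK_1\otimes\dots\otimes\cK_\ell$, where $\cK_i$ is an invertible $\LL(G_{U_i})$-$\LL(H_{W_i})$-bimodule. The product of the right dimensions of the $\cK_i$ is $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\cW\neq\cW'$, then the sets $W_i\cap W_i'$ do not cover $Y$. Hence
\[
e(\cU,\cW)\,e(\cU,\cW')\leq e\Big(X,\bigcup_i(W_i\cap W_i')\Big)=0.
\]
By Proposition~\ref{partitions}, $\sum_\cW e(\cU,\cW)=1$. The sum over one $H$-orbit of partitions $\cW$ is fixed by $G_\cU\times H$, so it is $0$ or $1$. Together with (V1), this proves the assertions about $H$-orbits and the first sum in (1).

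Next, parts (1) and (2) of Corollary~\ref{rules} give
\begin{equation}\label{symmetric}
\prod_i[H_{W_i}\prec G_{U_i}]=\prod_ie(U_i^c,W_i^c)=\prod_j\prod_{i\neq j}e(U_j,W_i^c)=e(\cU,\cW).
\end{equation}
So $e(\cU,\cW)$ does not change when the roles of $G$ and $H$ are exchanged. By Corollary~\ref{rules}(1), the hypothesis of Proposition~\ref{partitions} is also preserved under this exchange. The assertions about $G$-orbits and the second sum follow.

By (1) and \eqref{trace}, the bimodule $q\cH$ has right dimension $\varphi(1)=t$ over $\LL(H_\cW)$. In the same way, it has left dimension $1/t$ over $\LL(G_\cU)$. It is therefore invertible. For each $i$, the projection $q$ belongs to $\cM^{G_{U_i}\times H_{W_i}}$. By its definition and \eqref{symmetric}, it is dominated by both $[G_{U_i}\prec H_{W_i}]$ and $[H_{W_i}\prec G_{U_i}]$. So Lemma~\ref{splitting} applies and gives (2).
\end{proof}

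\begin{proof}[\bf Proof of Theorem \ref{cantor}]
We first construct $\kappa$. By (V1) and (V2), the $G$-orbits of partitions $(U,U^c)$ are indexed by $[U]\in\Z/(n-1)\Z$, and similarly for $H$. By Lemma~\ref{matching}, there is a bijection $\kappa:\Z/(n-1)\Z\to\Z/(m-1)\Z$ such that $(U,U^c)$ and $(W,W^c)$ are matched if and only if $[W]=\kappa([U])$. If $\cU$ and $\cW$ are any matched partitions, then merging pieces shows that $[W_i]=\kappa([U_i])$ for every $i$.

Given $a,b\in\Z/(n-1)\Z$, choose a partition $(U_1,U_2,U_3)$ with $[U_1]=a$ and $[U_2]=b$, and a partition $(W_1,W_2,W_3)$ matched with it. Then $(U_1\cup U_2,U_3)$ is matched with $(W_1\cup W_2,W_3)$. Hence $\kappa(a+b)=[W_1]+[W_2]=\kappa(a)+\kappa(b)$. So $\kappa$ is a group isomorphism, and
\[
\kappa(r)=\kappa([U_1]+[U_2]+[U_3])=[W_1]+[W_2]+[W_3]=s.
\]

\begin{claim}\label{t1}
In Lemma~\ref{matching}(2), every $\cK_i$ has right dimension $1$. In particular, $t=1$.
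\end{claim}

\begin{proof}[Proof of Claim \ref{t1}]
Let $(U,U^c)$ and $(W,W^c)$ be matched. By Lemma~\ref{matching}(2), the range of $e(U,W)e(U^c,W^c)$, viewed as an $\LL(G_U)$-$\LL(H_W)$-bimodule, is a multiple of one invertible bimodule. So all of its irreducible subbimodules have the same right dimension. This number does not change when $(U,W)$ is replaced by $(gU,hW)$. It therefore depends only on $[U]$, and we denote it by $\chi([U])\in\mathbb R_+^*$.

Now let $\cU$ and $\cW$ be arbitrary matched partitions. By \eqref{merge} we have $e(\cU,\cW)\leq e(U_i,W_i)e(U_i^c,W_i^c)$. So $\cK_i$ is isomorphic to one of the irreducible subbimodules just considered, and its right dimension is $\chi([U_i])$. It follows that
\[
t=\chi([U_1])\cdots\chi([U_\ell])\quad\text{for every partition $\cU$ of $X$.}
\]
Comparing the partitions $(U_1,U_2,U_3)$ and $(U_1\cup U_2,U_3)$ gives $\chi(a+b)=\chi(a)\chi(b)$ for all $a,b$. Since $\Z/(n-1)\Z$ is finite and $\mathbb R_+^*$ is torsion-free, $\chi$ is identically $1$.
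\end{proof}

We may now take $d=1$ and $p=1$, so that $\cH=\LL^2(N)$. Let $\cU$ and $\cW$ be matched and put $q=e(\cU,\cW)$. By Claim~\ref{t1}, $\cK_i\cong\LL^2(\LL(H_{W_i}))$, with the left action given by a $*$-isomorphism $\theta_i:\LL(G_{U_i})\to\LL(H_{W_i})$. Let $u\in q\cH$ be the vector that corresponds to $1\otimes\dots\otimes1$. Then
\[
\theta(x)u=u\,\theta_i(x),\qquad x\in\LL(G_{U_i}),\quad1\leq i\leq\ell.
\]
The vectors $uv_h$, $h\in H_\cW$, are orthonormal. If $h\notin H_\cW$, then $uv_h$ is orthogonal to $q\cH$ by Lemma~\ref{matching}(1). Hence $\tau(u^*uv_h)=\tau(v_h)$ for all $h\in H$, and so $u^*u=1$. Thus $u$ is a unitary in $N$, and $\theta(\LL(G_{U_i}))=u\LL(H_{W_i})u^*$ for every $i$.

By Lemma~\ref{matching}, every partition of $X$ and every partition of $Y$ belongs to a matched pair. The statement for the decomposition with a single piece is trivial, so the proof is complete.
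\end{proof}

\section{Applications: classification results and fundamental groups}\label{applications}

\subsection{Higman--Thompson groups}

\begin{proof}[\bf Proof of Corollary \ref{classification}]
The implications $(4)\Rightarrow(1)\Rightarrow(2)$ are clear, and $(3)\Rightarrow(4)$ is part of \eqref{pardo}. Assume (2). Theorem~\ref{cantor} gives an isomorphism $\Z/(n-1)\Z\to\Z/(m-1)\Z$ that sends $r$ to $s$. So $n=m$, and $r$ and $s$ have the same order modulo $n-1$. This is (3).
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{fundamental}]
Apply Theorem~\ref{cantor} with $G=H=V_{n,r}$.
\end{proof}

\subsection{Thompson's three groups}

\begin{proof}[\bf Proof of Corollary \ref{FTV}]
The factor $\LL(F)$ is McDuff \cite{Jo98}, so all of its amplifications have property Gamma. The groups $T$ and $V$ are not inner amenable \cite{HO17}, so $\LL(T)$ and $\LL(V)$ do not have property Gamma \cite{Ef75}. The remaining pair, $T=T_{2,1}$ and $V=V_{2,1}$, is covered by Theorem~\ref{circle}.
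\end{proof}

\subsection{Brin--Thompson groups}

\begin{proof}[\bf Proof of Corollary \ref{brin}]
Let $G=kV_{n,r}$ with $k\geq2$ and $H=V_{m,s}$, and suppose that $\LL(G)\cong\LL(H)^t$. By Theorem~\ref{cantor} we may identify $\LL(G)=\LL(H)$, and for every clopen set $W\neq Y$ the algebra $\LL(H_W)$ is unitarily conjugate to $\LL(G_U)$ for some clopen set $U\neq X$. By the analogue of \eqref{quasiregular} for $G$, the representation $\rho_W$ is then the permutation representation of $G$ on $G/G_U\times G$, where $G$ acts on the second factor by conjugation. Choosing $x\notin U$ gives an equivariant map $(gG_U,g')\mapsto gx$ from this set to $X$. So $\rho$ is the permutation representation of a $G$-set $I$ that admits an equivariant map to $X$.

Let $\Sigma\cong V_{n,r}$ be the subgroup of $G$ that acts on the first factor of $X=(\{1,\dots,r\}\times C_n)\times C_n^{k-1}$. It commutes with the copy of $V_{n,1}$ that acts on the last coordinate. By Lemma~\ref{almost}, there is a $\Sigma$-invariant mean on $I$. Pushing it forward gives a $V_{n,r}$-invariant probability measure on $\{1,\dots,r\}\times C_n$. But by (P), every proper clopen subset of this space has arbitrarily many disjoint translates, and so has measure zero. This is a contradiction.
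\end{proof}

\small
\begin{thebibliography}{CIOS23}

\bibitem[BMO20]{BMO20} J.~Bannon, A.~Marrakchi and N.~Ozawa, \emph{Full factors and co-amenable inclusions}, Comm. Math. Phys. \textbf{378} (2020).

\bibitem[BZ22]{BZ22} E.~Bashwinger and M.~C.~B.~Zaremsky, \emph{Non-inner amenability of the Higman--Thompson groups}, arXiv preprint (2022).

\bibitem[Bri04]{Br04} M.~G.~Brin, \emph{Higher dimensional Thompson groups}, Geom. Dedicata \textbf{108} (2004).

\bibitem[Bro87]{Br87} K.~S.~Brown, \emph{Finiteness properties of groups}, J. Pure Appl. Algebra \textbf{44} (1987).

\bibitem[CFP96]{CFP96} J.~W.~Cannon, W.~J.~Floyd and W.~R.~Parry, \emph{Introductory notes on Richard Thompson's groups}, Enseign. Math. \textbf{42} (1996).

\bibitem[CIOS23]{CIOS23} I.~Chifan, A.~Ioana, D.~Osin and B.~Sun, \emph{Wreath-like products of groups and their von Neumann algebras I: W$^*$-superrigidity}, Ann. of Math. \textbf{198} (2023).

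\bibitem[Co76]{Co76} A.~Connes, \emph{Classification of injective factors}, Ann. of Math. \textbf{104} (1976).

\bibitem[dSDK23]{dSDK23} R.~de Santiago, P.~DeBonis and K.~Khan, \emph{McDuff and prime von Neumann algebras arising from Thompson-like groups}, arXiv preprint (2023).

\bibitem[DMP14]{DMP14} W.~Dicks and C.~Mart\'inez-P\'erez, \emph{Isomorphisms of Brin--Higman--Thompson groups}, Israel J. Math. \textbf{199} (2014).

\bibitem[Ef75]{Ef75} E.~G.~Effros, \emph{Property $\Gamma$ and inner amenability}, Proc. Amer. Math. Soc. \textbf{47} (1975).

\bibitem[Fa03]{Fa03} D.~S.~Farley, \emph{Proper isometric actions of Thompson's groups on Hilbert space}, Int. Math. Res. Not. (2003).

\bibitem[HO17]{HO17} U.~Haagerup and K.~K.~Olesen, \emph{Non-inner amenability of the Thompson groups $T$ and $V$}, J. Funct. Anal. \textbf{272} (2017).

\bibitem[Hi74]{Hi74} G.~Higman, \emph{Finitely presented infinite simple groups}, Notes on Pure Mathematics \textbf{8}, Australian National University, Canberra, 1974.

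\bibitem[HI25]{HI25} C.~Horbez and A.~Ioana, \emph{Rigidity for graph product von Neumann algebras}, arXiv:2508.03662.

\bibitem[Hu09]{Hu09} B.~Hughes, \emph{Local similarities and the Haagerup property}, with an appendix by D.~S.~Farley, Groups Geom. Dyn. \textbf{3} (2009).

\bibitem[IPV13]{IPV13} A.~Ioana, S.~Popa and S.~Vaes, \emph{A class of superrigid group von Neumann algebras}, Ann. of Math. \textbf{178} (2013).

\bibitem[IPR24]{IPR24} I.~Ishan, J.~Peterson and L.~Ruth, \emph{Von Neumann equivalence and properly proximal groups}, Adv. Math. \textbf{438} (2024).

\bibitem[IM22]{IM22} Y.~Isono and A.~Marrakchi, \emph{Tensor product decompositions and rigidity of full factors}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{55} (2022).

\bibitem[Jo98]{Jo98} P.~Jolissaint, \emph{Central sequences in the factor associated with Thompson's group $F$}, Ann. Inst. Fourier \textbf{48} (1998).

\bibitem[OAI26]{OAI26} OpenAI, \emph{An isomorphism of the free group factors}, preprint (September 2026), \texttt{github.com/openai/math}.

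\bibitem[OP04]{OP04} N.~Ozawa and S.~Popa, \emph{Some prime factorization results for type II$_1$ factors}, Invent. Math. \textbf{156} (2004).

\bibitem[Pa11]{Pa11} E.~Pardo, \emph{The isomorphism problem for Higman--Thompson groups}, J. Algebra \textbf{344} (2011).

\bibitem[PS12]{PS12} J.~Peterson and T.~Sinclair, \emph{On cocycle superrigidity for Gaussian actions}, Ergodic Theory Dynam. Systems \textbf{32} (2012).

\bibitem[Po06a]{Po06a} S.~Popa, \emph{On a class of type II$_1$ factors with Betti numbers invariants}, Ann. of Math. \textbf{163} (2006).

\bibitem[Po06b]{Po06b} S.~Popa, \emph{Strong rigidity of II$_1$ factors arising from malleable actions of $w$-rigid groups, I}, Invent. Math. \textbf{165} (2006).

\bibitem[Po08]{Po08} S.~Popa, \emph{On the superrigidity of malleable actions with spectral gap}, J. Amer. Math. Soc. \textbf{21} (2008).

\bibitem[Ru89]{Ru89} M.~Rubin, \emph{On the reconstruction of topological spaces from their groups of homeomorphisms}, Trans. Amer. Math. Soc. \textbf{312} (1989).

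\bibitem[Sh26]{Sh26} D.~Shlyakhtenko, \emph{On the II$_1$ factors of Fuchsian groups}, arXiv:2609.11074.

\bibitem[Si11]{Si11} T.~Sinclair, \emph{Strong solidity of group factors from lattices in $\mathrm{SO}(n,1)$ and $\mathrm{SU}(n,1)$}, J. Funct. Anal. \textbf{260} (2011).

\bibitem[Va07]{Va07} S.~Vaes, \emph{Rigidity results for Bernoulli actions and their von Neumann algebras (after Sorin Popa)}, Ast\'erisque \textbf{311} (2007).

\bibitem[Va08]{Va08} S.~Vaes, \emph{Explicit computations of all finite index bimodules for a family of II$_1$ factors}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{41} (2008).

\end{thebibliography}

\end{document}
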